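\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\ui}{\mathrm{i}}
\newcommand{\ue}{\mathrm{e}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\R}{\mathbb{R}}
\begin{document}
\title{The Gutzwiller Trace Formula with Spin at Logarithmic Times, without Hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The trace formula for Dirac-Hamiltonians is known for periodic orbits of bounded period, provided these are non-degenerate. We prove that for an arbitrary bounded smooth vector potential, and for almost every electrostatic potential of high finite regularity, it holds up to times $c\log(1/\hbar)$. No assumption on the dynamics is made, so that elliptic orbits, self-retracing orbits and mixed phase spaces are included. For test functions whose Fourier transforms decay at a sufficient exponential rate, the sum over all periodic orbits, with its spin weights, converges absolutely and gives the weighted spectral density up to a prescribed power of $\hbar$. For smooth potentials any given time scale $o(\log(1/\hbar))$ can be reached.
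\end{abstract}

Gutzwiller \cite{Gut} wrote the density of states as a sum over all periodic orbits of a classical system. The mathematical versions of his formula, from \cite{CdV,DG} to \cite{CRR}, retain only orbits whose periods lie below a bound independent of $\hbar$. The same restriction applies to the formula for particles with spin, due to Bolte and Keppeler \cite{BK} and presented with observables by Bolte \cite{Bol}. There every orbit carries a weight that records the precession of the spin.

Longer times have been reached for uniformly hyperbolic dynamics. Jakobson, Polterovich and Toth \cite{JPT} treated negatively curved surfaces and Faure \cite{Fau} quantised Anosov maps. Recently Moy \cite{Moy} proved a formula up to times $c\log(1/\hbar)$ for scalar operators at Anosov energy levels. A single elliptic orbit puts a system outside the scope of these results, and particles in potential wells commonly have such orbits.

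Without hyperbolicity one needs to know how close to degenerate an orbit of period $T$ can be. Generic potentials have only non-degenerate orbits, see Bernard \cite{Ber} and the references there, but this gives no rate. The known rates for typical systems decay faster than exponentially. They are due to Yomdin \cite{Yom} and to Kaloshin and Hunt \cite{KH} for maps, and to Canzani and Galkowski \cite{CG} for geodesic flows. The last authors obtain $\exp(-CT^{\Omega})$ with $\Omega>1$ growing with the regularity, which corresponds to times $(\log(1/\hbar))^{1/\Omega}$.

Below we prove the trace formula of \cite{BK,Bol} up to times $c\log(1/\hbar)$ for almost every electrostatic potential. On the classical side we obtain the rate $\ue^{-\Lambda T}$, and on the quantum side a remainder that is polynomial in this rate. Perturbing on all length scales is an idea taken from \cite{Yom,CG}. We replace the induction over the period used there by a bound on the number of scales at which an orbit can return. This is a quantitative relative of an observation of Shub and Sullivan \cite{SS}, see also \cite{CMY}. Degeneracies are then removed by monotonicity, as in Wegner's estimate \cite{Weg}. The quantum part follows the coherent state method of \cite{CR,CRR}.

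\section{Dirac-Hamiltonians}

In units where the charge and the speed of light equal one, we consider
\[
\hat H=\boldsymbol\alpha\cdot(-\ui\hbar\nabla-A(x))+m\beta+\varphi(x)
\quad\text{on }L^2(\R^3,\mathbb C^4),\qquad m>0 .
\]
We fix smooth potentials $A$ and $\varphi_0$, bounded with all derivatives, with $\varphi_0\to0$ at infinity. The case $A=0$ is allowed. We also fix $E\in(-m,m)$ such that $E\pm m$ are regular values of $\varphi_0$. The potential $\varphi$ will be a small, compactly supported perturbation of $\varphi_0$.

\subsection{Weyl Representation}

The Weyl symbol of $\hat H$ has the doubly degenerate eigenvalues
\[
H^\pm(z)=\varphi(x)\pm\sqrt{|p-A(x)|^2+m^2},\qquad z=(x,p).
\]
Their energy shells $\Omega_E^\pm$ are compact and contain no critical points. We write $\ud\Omega$ for the Liouville measure. For either sign, $X$ denotes the Hamiltonian vector field and $z_t=\Phi^t(z)$ its flow, and $F_t=D\Phi^t(z)$.

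Let $V_\pm(z)$ be the $4\times2$ blocks of the Foldy--Wouthuysen matrix, which map $\mathbb C^2$ isometrically onto the two eigenspaces. In these frames the spin transport matrix solves
\begin{equation}\label{spin}
\partial_t d(z,t)+\ui\,h_1^\pm(z_t)\,d(z,t)=0,\qquad d(z,0)=1 ,
\end{equation}
where the hermitian matrix $h_1^\pm$ generates the Thomas precession \cite{BK,PST}.

A periodic orbit $\gamma$ on $\Omega_E^+$ or $\Omega_E^-$ has a period $T_\gamma\ne0$, a primitive period $T_\gamma^\#$, an action $S_\gamma$, a Maslov index $\mu_\gamma$ and a monodromy matrix $M_\gamma$. Sums over $\gamma$ include positive and negative repetitions.

\subsection{Spectra and Observables}

The spectrum of $\hat H$ in $(-m,m)$ is discrete, with eigenvalues $E_n$ and normalised eigenspinors $\psi_n$. Fix $\chi\in C_c^\infty(-m,m)$ and a Weyl operator $\hat B$ whose $4\times4$ symbol $B$ is bounded with all derivatives. Put $B^\pm=V_\pm^*BV_\pm$. For $\rho(\lambda)=\frac1{2\pi}\int\tilde\rho(t)\ue^{-\ui\lambda t}\ud t$ the trace formula has the form
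\begin{multline}\label{TF}
\sum_n\chi(E_n)\langle\psi_n,\hat B\psi_n\rangle\,\rho\Big(\frac{E_n-E}{\hbar}\Big)\\
=\sum_{k=0}^{N+1}\hbar^{k-2}\mathcal W_k(\rho)
+\sum_\gamma\ue^{\ui S_\gamma/\hbar}\sum_{k=0}^{N-1}\hbar^k\mathcal A_{\gamma,k}(\rho)+R_N(\rho,\hbar).
\end{multline}
Here $\mathcal W_k$ and $\mathcal A_{\gamma,k}$ are linear combinations, independent of $\hbar$, of derivatives of $\tilde\rho$ at $0$ and at $T_\gamma$, respectively. The leading ones are
\begin{align}
\mathcal W_0&=\frac{\chi(E)\tilde\rho(0)}{(2\pi)^3}\sum_\pm\int_{\Omega_E^\pm}\tr B^\pm\,\ud\Omega,\nonumber\\
\mathcal A_{\gamma,0}&=\frac{\chi(E)\tilde\rho(T_\gamma)}{2\pi}\,
\frac{\ue^{-\ui\pi\mu_\gamma/2}}{|\det(M_\gamma-1)|^{1/2}}
\int_0^{T_\gamma^\#}\tr\big(B^\pm(z_s)\,d(z_s,T_\gamma)\big)\,\ud s .\label{amp}
\end{align}
In \cite{BK,Bol} the function $\tilde\rho$ is fixed and compactly supported, and the orbits are assumed to be non-degenerate. We shall remove both conditions for typical $\varphi$.

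\subsection{Typical Potentials}

Choose $\theta\in C_c^\infty(\{|y|<1\})$ with $\theta\ge0$ and $\theta=1$ on $|y|\le1/2$. Choose a ball containing the unit neighbourhood of $\{|\varphi_0|\ge(m-|E|)/2\}$. For $j\geq0$ let $\ell_j=2^{-j}$, and let $\mathcal L_j$ be the part of the lattice $\frac14\ell_j\mathbb Z^3$ in this ball. We set
\begin{equation}\label{random}
\varphi(x)=\varphi_0(x)+\varepsilon\sum_{j\ge0}a_j\sum_{x_*\in\mathcal L_j}
(\theta\,\omega_{j,x_*})\Big(\frac{x-x_*}{\ell_j}\Big),\qquad 0<a_j\le\ell_j^{12}.
\end{equation}
The $\omega_{j,x_*}$ are independent and uniformly distributed in the unit ball of the space of real polynomials of degree at most two, with a fixed Euclidean norm. We call each summand a \emph{bump}.

The perturbation is $O(\varepsilon)$ in $C^{11}$, and in $C^{\kappa-1}$ if $a_j=\ell_j^\kappa$. We fix any $\varepsilon>0$ so small that, uniformly in $\omega$, the shells stay over the chosen ball and $|X|$ is bounded below on them. Nothing in (\ref{random}) depends on $\hbar$.

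\begin{theorem}\label{main}
For every $N\ge1$ there is an integer $k_N\ge12$ with the following property. Let $a_j=\ell_j^\kappa$ with an integer $\kappa>k_N$. Then there is $\Gamma>0$ such that, for almost every $\omega$, all periodic orbits of energy $E$ are non-degenerate and
\[
\sum_\gamma\sum_{k<N}|\mathcal A_{\gamma,k}(\rho)|\le C_\omega\|\rho\|_\Gamma,\qquad
|R_N(\rho,\hbar)|\le C_\omega\,\hbar^N\|\rho\|_\Gamma
\]
for all $0<\hbar\le1$ and all $\rho$ with
\[
\|\rho\|_\Gamma:=\max_{k\le k_N}\sup_t\ue^{\Gamma|t|}|\tilde\rho^{(k)}(t)|<\infty .
\]
In particular, $R_N=O(\hbar^{N-1/2})$ if $\tilde\rho$ is bounded in $C^{k_N}$ and supported in $|t|\le(2\Gamma)^{-1}\log(1/\hbar)$.
\end{theorem}

\begin{theorem}\label{smooth}
Let $T(\hbar)$ increase to infinity as $\hbar\to0$, with $T(\hbar)=o(\log(1/\hbar))$. The $a_j$ can be chosen such that $\varphi\in C^\infty$ and, for almost every $\omega$ and every $N$,
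\[
|R_N(\rho,\hbar)|\le\hbar^{N-o(1)}\|\tilde\rho\|_{C^{k_N}}
\quad\text{whenever }\operatorname{supp}\tilde\rho\subset[-T(\hbar),T(\hbar)].
\]
\end{theorem}

\section{Periodic Orbits}

Constants $c,C$ in this section are uniform in $\omega$. Fix $\tau_0\in(0,1/4)$ such that, near the shells, $X$ changes by at most $|X|/20$ along an orbit during a time $3\tau_0$. With $\xi$ running over the unit vectors orthogonal to $X(z)$ and $\nabla H^\pm(z)$, define
\begin{align*}
\nu(z,t)&=|z_t-z|+\min_\xi\operatorname{dist}\big(F_t\xi-\xi,\ \R X(z)\big),\\
\delta(T)&=\min\{1,\ \nu(z,t):\ z\in\Omega_E^+\cup\Omega_E^-,\ \tau_0\le t\le T\}.
\end{align*}
Thus $\delta(T)$ is small if some orbit is both almost periodic and almost degenerate.

\begin{proposition}\label{classical}
For every $\kappa\ge12$ there are $\Lambda(\kappa)\geq1$ and $T_0(\kappa)$ such that
\[
\mathbb P\big(\delta(T)\le\ue^{-\Lambda T}\big)\le\ue^{-T}
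\]
whenever $T\ge T_0$ and $a_j\ge\ell_j^\kappa$ for all $j\le\Lambda T$.
\end{proposition}

We treat one shell and omit the sign. Let $L=\ue^{C_1T}$, with $C_1\ge1$ a large constant such that the first two derivatives of $\Phi^t$ are bounded by $L$ for $|t|\le4T$. Throughout, $T$ is large.

\subsection{Close Returns}

We first show that the distances between the strands of an orbit leave a wide gap. The gap occurs at one of fifteen scales, however long the orbit is.

\begin{lemma}\label{gap}
Let $z\in\Omega_E$ and $\vartheta\ge2$. There is $r$ with $L^{-25\vartheta^{14}}\le r\le L^{-25}$ and the following property. If $-2\le s\le s'\le T+2$ and $|z_s-z_{s'}|\le r^2$, then $|z_s-z_{s''}|\le r^{\vartheta-1}$ for some $s''=s'+O(Lr^2)$.
\end{lemma}

\begin{proof}
Put $w_t=z_t-z$. The group law and Taylor's theorem give, for $0\le s,t\le4T$,
\begin{equation}\label{group}
w_{s+t}=w_s+F_sw_t+O(L|w_t|^2),\qquad F_{s+t}=F_sF_t+O(L^2|w_t|).
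\end{equation}
Call $t\in[\tau_0,2T]$ a \emph{return} if $w_t\perp X(z)$. We claim that there are no eight returns $t_i$ whose distances $d_i=|w_{t_i}|>0$ satisfy $d_1\le L^{-25}$ and $d_{i+1}\le L^{-25}d_i$.

Suppose there are, and let $e_i=w_{t_i}/d_i$. Comparing the expressions for $w_{t_i+t_j}$ and $w_{t_j+t_i}$ yields
\begin{equation}\label{tri1}
(F_{t_j}-1)e_i=O(L^{-24})\qquad(j>i).
\end{equation}
On the other hand, we shall show that
\begin{equation}\label{tri2}
|(F_{t_i}-1)e_i|\ge L^{-2}\qquad(i\le7).
\end{equation}
Assume that (\ref{tri2}) fails for some $i$. Define $p_0=0$, and $p_{n+1}=p_n+t_i$ if $p_n<t_{i+1}$, $p_{n+1}=p_n-t_{i+1}$ otherwise. This walk stays in $[0,4T]$. Hence there are $n<n'\le CT$ with $|p_{n'}-p_n|<\tau_0$. Since $t_{i+1}\ge\tau_0$, the number $k$ of upward steps between $n$ and $n'$ is positive.

By (\ref{group}), (\ref{tri1}) and the assumption, each step changes $F_pe_i$ by $O(L^{-1})$. So $F_pe_i=e_i+O(T/L)$ along the first $n'$ steps. By (\ref{group}) again, an upward step changes $w_p$ by $d_i(e_i+O(T/L))$, and a downward step changes it by $O(L^{-24}d_i)$. Therefore
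\[
z_{p_{n'}}-z_{p_n}=d_i\big(ke_i+O(T^2/L)\big),\qquad |z_{p_n}-z|=O(Td_i).
\]
This chord is non-zero and almost orthogonal to $X(z)$. But it belongs to an orbit segment of duration less than $\tau_0$ that starts close to $z$, so it is almost parallel to $X(z)$. This contradiction proves (\ref{tri2}).

The vectors $e_1,\dots,e_7\in\R^6$ satisfy a relation $\sum c_ie_i=0$ with $\max|c_i|=1$. Applying $F_{t_i}-1$ and using (\ref{tri1}), (\ref{tri2}) gives
\[
|c_i|\le CL^{-22}+CL^3\sum_{j>i}|c_j| .
\]
Descending from $i=7$ we find $|c_i|\le CL^{-4}$ for all $i$. This is absurd, and the claim follows.

Now let $r_k=L^{-25\vartheta^k}$. By the claim, one of the intervals $(r_k^\vartheta,r_k]$, $k=0,2,\dots,14$, contains no distance of a return. Let $r$ be its upper end. For $s,s'$ as in the statement we have $|w_{s'-s}|\le Lr^2$. If $s'-s\le2\tau_0$, then $s'-s=O(Lr^2)$ and we take $s''=s$. Otherwise a change of $s'-s$ by $O(Lr^2)$ produces a return. Its distance is at most $r$, hence at most $r^\vartheta$. Applying $\Phi^s$ finishes the proof.
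\end{proof}

\subsection{Isolating a Strand}

A potential acts in configuration space, where an orbit may cross or retrace itself. A \emph{visit} is one passage of the projected orbit through a small ball. On the shell the speed is a function of the position. Where it is bounded below, visits are almost straight and are separated by times at least $c$.

\begin{lemma}\label{isolate}
Let $K\geq1$. There is $\Lambda_1(K)$ such that for every $z\in\Omega_E$ with speed at least $c$ there are a dyadic $\ell\in[\ue^{-\Lambda_1T},L^{-25}]$ and a time $|s_0|\le1/2$ with the following property. Let $x^0$ be the position at time $s_0$. Every visit of $\{z_s:-1\le s\le T+1\}$ to the ball $|x-x^0|\le10\ell$ is, as an unoriented curve, within $\ell^K$ in $C^1$ of the visit at time $s_0$. The speed at $x^0$ is at least $c/2$.
\end{lemma}

\begin{proof}
Take $r$ from Lemma \ref{gap} with $\vartheta=30K^2$. Put the origin at the position of $z$ and the $x_3$-axis along its velocity. There are $O(T)$ visits to the ball of radius $3r^4$, and during each the direction changes by $O(r^4)$.

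Call a visit transversal if it enters at an angle at least $r^3$ to the axis. The others are parallel or antiparallel, and are graphs over $x_3$ with slope $O(r^3)$ and bounded second derivative. Two visits of the same one of these two types come within $O(r^3)$ of each other in phase space. By Lemma \ref{gap} their graphs agree up to $O(r^{\vartheta-1})$ in $C^1$.

Let $f$ be the graph through $z$ and $\tilde f$ an antiparallel graph, if there is one. Put $\lambda=r^{20K}$. We distinguish two cases.
\begin{enumerate}
\item There is no $\tilde f$, or $|f-\tilde f|\le\lambda$ on $|x_3|\le r^4$. In the latter event $|f'-\tilde f'|\le C\sqrt\lambda$ by interpolation. Let $\mathcal J=[-r^4/2,r^4/2]$.
\item At some point of $|x_3|\le r^4$ one has $|f-\tilde f|>\lambda$. Let $\mathcal J$ be the interval of length $\lambda$ centred there. On $\mathcal J$ we have $|f-\tilde f|\ge\lambda/2$.
\end{enumerate}
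Choose a dyadic $\ell$ with $\frac12r^4|\mathcal J|<\ell\le r^4|\mathcal J|$. The points of the graph of $f$ within $10\ell$ of a given transversal visit have $x_3$ in a set of diameter $O(\ell r^{-3})$. The total measure of these sets is $O(Tr|\mathcal J|)<|\mathcal J|$. So there is a point $x^0$ of the graph over $\mathcal J$ whose $10\ell$-ball meets no transversal visit.

In the first case $\ell\asymp r^8$, and the remaining visits deviate from $f$ by $O(r^{10K})\le\ell^K$. In the second case $\ell\asymp r^{20K+4}\ll\lambda$. Then only parallel visits remain, and they deviate by $O(r^{\vartheta-1})\le\ell^K$.
\end{proof}

\subsection{Passage through a Bump}

Consider one bump, with scale $\ell=\ell_j$, amplitude $a=\varepsilon a_j$, centre $x_*$ and coefficient $\omega_*$. All other coefficients are held fixed. Let an oriented axis pass through a point $x^1$ with $|x^1-x_*|\le\ell/3$, at which the speed on the shell is bounded below. Write $x=x^1+\ell(q,s)$, where $s\in\R$ runs along the axis and $q\in\R^2$.

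The bump is supported in $|(q,s)|\le4/3$. On the planes $s=\pm2$ we parametrise the part of the shell with a given direction of crossing by
\[
\zeta=(q,P),\qquad P=p_\perp-A_\perp(x^1).
\]
Poincar\'e maps between these planes preserve the form $\sigma=\ud q\wedge\ud P$. Let $J$ be the standard symplectic matrix. Near $\zeta=0$ let $S^+$ be the passage map from $s=-2$ to $s=2$, and $S^-$ the one from $s=2$ to $s=-2$. Reversal of the velocity acts on each plane as a map $R$ with
\begin{equation}\label{rev}
R(0)=O(\ell),\qquad DR=\operatorname{diag}(1,1,-1,-1)+O(\ell).
\end{equation}
We shall vary $\omega_*$ along the five-dimensional space $\mathcal V$ of the polynomials
\[
u=(u_1+su_2)\cdot q+u_3|q|^2,\qquad u_1,u_2\in\R^2,\ u_3\in\R .
\]

\begin{lemma}\label{local}
Let $\omega_*$ and $\omega_*+u$ lie in the unit ball, $u\in\mathcal V$, and let $S_\lambda^\pm$ be the passage maps for $\omega_*+\lambda u$, $0\le\lambda\le1$. At points $\zeta=O(\ell)$ write $\partial_\lambda DS_\lambda^\pm=DS_\lambda^\pm\,J\mathsf Q^\pm_\lambda$. Then $\mathsf Q_\lambda^\pm$ is symmetric and $O(a|u|)$. For small $\ell$, one of the following holds at all such points:
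\begin{enumerate}
\item[(a)] $|S_1^+\zeta-S_0^+\zeta|\ge ca|u|$;
\item[(b)] $\operatorname{sgn}(u_3)\,\mathsf Q_\lambda^\pm\ge ca|u|$ for both signs and all $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Solve $H=E$ for the momentum $p_3$ along the axis and put $\mathcal K=-p_3$. The motion is then $\ud\zeta/\ud s=J\nabla\mathcal K$, and $\partial_\lambda\mathcal K=a\theta u/\dot x_3$, where $\theta$ now denotes the cut-off of the bump. Variation of constants gives
\begin{equation}\label{vary}
\partial_\lambda S_\lambda^\pm=DS_\lambda^\pm\,J\nabla I,\qquad
I(\zeta)=a\int_{-2}^2\frac{\theta u}{|\dot x_3|}\,\ud s .
\end{equation}
The integral is taken along the passage that starts at $\zeta$. Its sign is the same for both directions, because $\ud s/\dot x_3$ is a positive multiple of $\ud t$.

In the rescaled variables, $\mathcal K$ is within $O(\ell)$ in $C^4$ of $\mathrm{const}\pm(p_0^2-|P|^2)^{1/2}$, with a constant $p_0$ between $c$ and $C$. Hence $I=I^0+O(a\ell|u|)$ in $C^2$, where $I^0$ is computed along straight lines. Similarly $S^\pm_\lambda$ is within $O(\ell)$ in $C^2$ of the free passage map.

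A vector $\xi$ at $\zeta=0$ defines a variation $q_\xi(s)$ of the axis. The map $\xi\mapsto q_\xi$ is an isomorphism onto the affine functions of $s$. With $v_0$ the speed along the axis,
\[
\nabla I^0(0)\cdot\xi=\frac a{v_0}\int\theta\,(u_1+su_2)\cdot q_\xi(s)\,\ud s .
\]
If $u_1=u_2=0$, then also
\[
\nabla^2I^0(0)[\xi,\xi]=\frac{2au_3}{v_0}\int\theta\,|q_\xi(s)|^2\,\ud s .
\]
Now $\theta\geq0$, and $\theta=1$ on a segment of the axis of length $1/2$. Integrating (\ref{vary}) over $\lambda$, and differentiating it in $\zeta$, we obtain
\begin{align*}
|S_1^+\zeta-S_0^+\zeta|&\ge ca(|u_1|+|u_2|)-Ca\ell|u|,\\
\mathsf Q_\lambda^\pm&=au_3Q^\pm+O\big(a(|u_1|+|u_2|+\ell|u|)\big),\qquad Q^\pm\ge c .
\end{align*}
The matrix $\mathsf Q^\pm_\lambda$ is symmetric since $DS^\pm_\lambda$ is symplectic. For a small constant $c_1$, (b) holds if $|u_1|+|u_2|\le c_1|u|$, and (a) holds otherwise.
\end{proof}

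\subsection{Probability of a Degeneracy}

\begin{proof}[Proof of Proposition \ref{classical}]
Let $K\ge30$ be an integer to be fixed at the end, and let $\Lambda=2K\Lambda_1(K)$. Suppose that $\nu(z,t)\le\ue^{-\Lambda T}$ with $\tau_0\le t\le T$.

\emph{Step 1: decomposition of the orbit.} Replacing $z$ by $z_s$, $|s|\le1$, multiplies $\nu$ by at most $CL$. Since $\nabla\varphi$ is bounded away from zero where the velocity vanishes, we may thus assume that $z$ has speed at least $c$. Lemma \ref{isolate} provides $\ell=\ell_j$ and $x^0$, with $j\le\Lambda T$ and $\ue^{-\Lambda T}\le\ell^{2K}$. Choose $x_*\in\mathcal L_j$ within $\ell/4$ of $x^0$. From a fixed list of $O(\ell^{-5})$ axes for this bump, choose one with $|x^1-x^0|\le\ell^2$ whose direction is within $\ell$ of the velocity at $x^0$. Put $\eta=\ell^{K-2}$.

The visit at $x^0$ enters the plane $s=-2$ at a point $\zeta=O(\ell)$ and leaves $s=2$ at $\zeta'=S^+\zeta$. Number the visits $1,\dots,n+1$, where the first is this one and the last is the upward visit a time of about $t$ later. Then $n=O(T)$. Up to errors $\eta$, upward visits go from $\zeta$ to $\zeta'$, and downward visits from $R\zeta'$ to $R\zeta$.

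Let $G_i$ be the Poincar\'e map from the exit of visit $i$ to the entry of visit $i+1$. This part of the orbit keeps a distance $\ell/2$ from the bump. So $G_i$ is defined on a ball of radius $\ell^3$ and does not depend on $\omega_*$. Its first two derivatives are $O(L^2/\ell)$, hence at most $\ell^{-2}$. The linearised return map is a product
\begin{equation}\label{prod}
DG_n\,DS^\pm\cdots DG_1\,DS^+ .
\end{equation}
All its consecutive subproducts are bounded by $\ell^{-2}$, being linearised Poincar\'e maps. By the hypothesis on $\nu$, it moves some unit vector $\xi$ by at most $\eta$.

\emph{Step 2: labels.} Fix the bump and condition on all other coefficients. The \emph{coarse label} of the orbit consists of
\begin{itemize}
\item the axis and the number $n$;
\item the directions of the visits, and their times up to a small constant;
\item the points $\zeta,\zeta',\xi$, up to $\ell^{10}$.
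\end{itemize}
It determines the maps $G_i$. The second item takes at most $\ue^{CT}\le\ell^{-1}$ values if $C_1$ is large. So there are at most $\ell^{-C}$ coarse labels. Here and below, the constants in exponents of $\ell$ are absolute.

We claim that the pairs $(\zeta,\zeta')$ occurring with one coarse label can be covered by $\ell^{-C}\eta^{-4}$ balls of radius $\eta$. If two consecutive visits have the same direction, then for some $i$
\[
|G_i\zeta'-\zeta|\le\ell^{-3}\eta\quad\text{or}\quad|G_iR\zeta-R\zeta'|\le\ell^{-3}\eta .
\]
One of the two points then determines the other up to $\ell^{-C}\eta$, which gives the claim.

Otherwise the directions alternate. Then $RG_1$ moves $\zeta'$, and $G_2R$ moves $\zeta$, by $O(\ell^{-3}\eta)$. Let $\mathsf L$ be the differential of either map. By (\ref{rev}),
\[
\sigma(\mathsf Lv,\mathsf Lv')=-\sigma(v,v')+O(\ell)
\]
whenever $v,v',\mathsf Lv,\mathsf Lv'$ are bounded. Every three-dimensional subspace of $\R^4$ contains unit vectors with $\sigma(v,v')=1$. So $\mathsf L-1$ cannot have norm below $1/10$ on such a subspace, and it has at least two singular values $\geq1/10$. On the coarse ball $\mathsf L$ varies only by $O(\ell^8)$. Hence two coordinates of an approximate fixed point determine the other two up to $\ell^{-C}\eta$. Each of $\zeta,\zeta'$ is thus confined to $\ell^{-C}\eta^{-2}$ balls of radius $\eta$, and the claim follows.

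A \emph{fine label} is a coarse label together with an occurring pair $(\bar\zeta,\bar\zeta')$ from a $2\eta$-net of at most $\ell^{-C}\eta^{-4}$ points.

\emph{Step 3: one fine label.} Let $\mathsf M(\omega_*)$ be the product (\ref{prod}) with its factors evaluated at the appropriate points among $\bar\zeta,\bar\zeta',R\bar\zeta,R\bar\zeta'$. Only the factors $DS^\pm$ depend on $\omega_*$.

Expanding the product shows that changing each factor of (\ref{prod}) by at most $\eta'\le\ell^4$ changes each consecutive subproduct by at most $\ell^{-5}\eta'$. We use this with $\eta'=\ell^{-3}\eta$, and with $\eta'=O(a)=O(\ell^{12})$. It follows that the subproducts of $\mathsf M(\omega_*)$ are $O(\ell^{-2})$ for all $\omega_*$. It also follows that every $\omega_*$ producing an orbit with this label lies in the closed set $Z$ defined by
\[
|S^+\bar\zeta-\bar\zeta'|\le\ell^{-1}\eta,\qquad|\mathsf M(\omega_*)\xi-\xi|\le\ell^{-9}\eta
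\]
for some unit vector $\xi$ within $\ell^{10}$ of the labelled one.

We show that
\begin{equation}\label{diam}
\omega_*,\ \omega_*+u\in Z,\quad u\in\mathcal V\qquad\Longrightarrow\qquad a|u|\le\ell^{-10}\eta .
\end{equation}
In case (a) of Lemma \ref{local} this is immediate. In case (b) put $\mathsf M_\lambda=\mathsf M(\omega_*+\lambda u)$. Let $\mathsf P_i$ be the product of the factors that act before visit $i$, so that $\mathsf P_1=1$, and let $\mathsf Q_i$ be the matrix of Lemma \ref{local} for that visit. All factors are symplectic, whence
\[
\partial_\lambda\mathsf M_\lambda=\mathsf M_\lambda J\mathsf T_\lambda,\qquad
\mathsf T_\lambda=\sum_{i=1}^n\mathsf P_i^T\mathsf Q_i\mathsf P_i .
\]
All terms have the same sign. Thus $\operatorname{sgn}(u_3)\mathsf T_\lambda\ge ca|u|$, while $|\mathsf T_\lambda|\le\ell^{-5}a|u|$.

Let $\xi,\xi'$ be the almost fixed vectors of $\mathsf M_0,\mathsf M_1$. Then
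\[
\sigma(\mathsf M_0\xi,\mathsf M_1\xi')-\sigma(\xi,\xi')
=\int_0^1\sigma\big(\mathsf M_\lambda^{-1}\mathsf M_0\xi,\ J\mathsf T_\lambda\xi'\big)\,\ud\lambda .
\]
The left-hand side is $O(\ell^{-9}\eta)$. On the right we have $\mathsf M_\lambda^{-1}\mathsf M_0=1+O(\ell^7)$ and $\xi'=\xi+O(\ell^{10})$. So the integrand equals $\pm\xi^T\mathsf T_\lambda\xi+O(\ell^2a|u|)$, with a fixed sign. This proves (\ref{diam}). By Fubini's theorem along $\mathcal V$,
\[
\mathbb P(Z)\le C(\ell^{-10}\eta/a)^5 .
\]

\emph{Step 4: summation.} There are $O(\ell^{-3})$ bumps of scale $\ell$. Summing over them and over the labels, this scale contributes a probability at most
\[
\ell^{-C_2}\eta^{-4}\,\eta^5a^{-5}\le\varepsilon^{-5}\ell^{K-2-C_2-5\kappa},
\]
with an absolute constant $C_2$. Choose $K\ge C_2+5\kappa+3$. The sum over dyadic $\ell\le L^{-25}$ and over both shells is at most $4\varepsilon^{-5}L^{-25}$. This is below $\ue^{-T}$ for large $T$.
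\end{proof}

\section{Trace Formula}

The quantum part of the argument is deterministic.

\begin{proposition}\label{quantum}
For every $N$ there is $k_N$ with the following property. If $\sum_ja_j\ell_j^{-k_N}<\infty$, there are $C$ and $\Gamma_0$, independent of $\omega$, such that
\[
\sum_\gamma\sum_{k<N}|\mathcal A_{\gamma,k}(\rho)|+\hbar^{-N}|R_N(\rho,\hbar)|
\le C\Big(\frac{\ue^T}{\delta(T+1)}\Big)^{\Gamma_0}\|\tilde\rho\|_{C^{k_N}}
\]
whenever $T\ge1$, $\delta(T+1)>0$, $\operatorname{supp}\tilde\rho\subset[-T,T]$ and $0<\hbar\le1$.
\end{proposition}

Until the end of the proof we assume that $\varphi$ is smooth. Every expansion is truncated at an order that depends only on $N$. So the estimates involve only a finite number $k_N$ of derivatives of $\varphi$ and $\tilde\rho$.

\subsection{Semiclassical Spin Transport}

We use two standard results. The first is the decoupling of particles and anti-particles \cite{PST,BG}. For every $M$ there are Weyl operators $\hat U$ and $\hat h=\operatorname{diag}(\hat h^+,\hat h^-)$ such that
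\[
\hat U^*\hat U-1,\qquad\hat U\hat U^*-1,\qquad\hat H\hat U-\hat U\hat h
\]
are $O(\hbar^M)$ in norm. Their symbols are polynomials in $\hbar$. That of $\hat U$ starts with $(V_+,V_-)$, and
\[
h^\pm=H^\pm1_2+\hbar h_1^\pm+\dots
\]
is hermitian. Apart from $H^\pm$, all coefficients are bounded with their derivatives.

The second is the functional calculus \cite[Chs.~8, 9]{DS}. Up to any power of $\hbar$ in trace norm, $\chi(\hat H)$ is a Weyl operator with compactly supported symbol. Its leading term is $\chi$ of the symbol of $\hat H$.

By Duhamel's formula and the cyclicity of the trace, the left-hand side of (\ref{TF}) is therefore
\begin{equation}\label{reduced}
\sum_\pm\frac1{2\pi}\int\tilde\rho(t)\,\ue^{\ui Et/\hbar}\,
\Tr\big(\hat b^\pm\ue^{-\ui t\hat h^\pm/\hbar}\big)\,\ud t+O\big(T^2\hbar^{M-4}\|\tilde\rho\|_\infty\big).
\end{equation}
Here $b^\pm$ is a compactly supported $2\times2$ symbol with leading term $b_0^\pm=\chi(H^\pm)B^\pm$. We again omit the sign.

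\subsection{Coherent State Propagator}

We call a function of $(z,t)$ \emph{tame} if its derivatives, up to the order needed, are bounded by $\ue^{C(1+|t|)}$. By Gronwall's inequality $z_t-z$, $F_t$ and $d(z,t)$ are tame.

Let $g=\pi^{-3/4}\ue^{-x^2/2}$. Let $W_z$ be the unitary dilation by $\sqrt\hbar$ followed by the Weyl translation by $z$. It transforms the quantisation of a symbol $b$ into $\Op_1(b(z+\sqrt\hbar\,\cdot))$, where $\Op_1$ is Weyl quantisation with $\hbar=1$. Put
\[
\sigma(z,z')=x\cdot p'-p\cdot x',\qquad
S(z,t)=-\int_0^t\Big(\tfrac12\sigma(z_s,\dot z_s)+H\Big)\ud s .
\]
Following \cite{CR} and, for spin, \cite{BG2}, write
\[
\ue^{-\ui t\hat h/\hbar}W_zg=\ue^{\ui S/\hbar}\,W_{z_t}\,\hat F_t\,d(z,t)\,v(t),
\]
where $\hat F_t$ is the metaplectic operator of the path $F_t$ and $v(0)=g1_2$. Expand $h(z_t+\sqrt\hbar Y)$ in $\sqrt\hbar$. The terms up to order $\hbar$ are absorbed by $S$, $z_t$, $\hat F_t$ and (\ref{spin}). What remains is
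\[
\ui\,\partial_tv\sim\sum_{j\ge1}\hbar^{j/2}\Op_1\big(d^{-1}r_j(z_t,F_tY)\,d\big)\,v,
\]
where $r_j$ is a matrix polynomial in its second argument, of degree at most $j+2$ and parity $(-1)^j$. Iterating $M$ times and using Duhamel's formula, we get
\[
v=g1_2+\sum_{1\le j<M}\hbar^{j/2}\Op_1(P_j)g+O\big(\hbar^{M/2}\ue^{C(1+|t|)}\big)
\]
in $L^2$. The $P_j$ are polynomials of degree at most $3j$ and parity $(-1)^j$, with tame coefficients.

We evaluate the trace in (\ref{reduced}) in the states $W_zg$, and expand $\hat b^*W_zg$ by Taylor's theorem. The remainder is integrable in $z$ because $b$ has compact support. All scalar products are Gaussian integrals. With $w=z_t-z$, and up to $O(\hbar^{M/2-3}\ue^{CT}\|\tilde\rho\|_\infty)$, each term of (\ref{reduced}) becomes
\begin{equation}\label{osc}
\frac1{2\pi(2\pi\hbar)^3}\sum_{j<M}\hbar^{j/2}\iint\tilde\rho(t)\,
Q_j\Big(z,t,\frac w{\sqrt\hbar}\Big)\,\ue^{\ui\Psi(z,t)/\hbar}\,\ud z\,\ud t,
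\end{equation}
\[
\Psi=Et+S+\tfrac12\sigma(z,z_t)+\mathcal G_{z,t}(w).
\]
Here $\mathcal G$ is a complex quadratic form with tame coefficients. The overlap of two Gaussian Wigner functions gives
\[
\operatorname{Im}\mathcal G(w)=\tfrac12\,w^T(1+F_tF_t^T)^{-1}w .
\]
The $Q_j$ are polynomials of degree at most $3j$ and parity $(-1)^j$ in their last argument, with tame coefficients compactly supported in $z$. In particular
\begin{equation}\label{Q0}
Q_0=\langle g,\hat F_tg\rangle\,\tr\big(b_0(z)\,d(z,t)\big).
\end{equation}
Hamilton's equations give
\begin{equation}\label{dPsi}
\ud\Psi=(E-H)\,\ud t-\tfrac12\sigma(w,\ud z+\ud z_t)+\ud\big(\mathcal G(w)\big).
\end{equation}
So the critical points with $\operatorname{Im}\Psi=0$ are the zeros of $f(z,t)=(w,H-E)$. On a periodic orbit, $\Psi=S_\gamma$.

\subsection{Semiclassical Trace Formula}

\begin{proof}[Proof of Proposition \ref{quantum}]
Split $\tilde\rho$ into parts supported in $|t|<3\tau_0$ and in $|t|>2\tau_0$. For the first part the critical manifold is $\Omega_E\times\{0\}$. The fixed-time stationary phase argument of \cite{CRR} applies to (\ref{osc}) and gives the terms $\mathcal W_k$. For the second part it suffices to treat $t>0$, since negative times follow by taking adjoints.

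Let $\Delta=\ue^{CT}/\delta(T+1)$, with $C$ so large that $\Delta$ bounds all tame quantities. Exponents $O(1)$ of $\Delta$ will depend only on $N$, and we normalise $\|\tilde\rho\|_{C^{k_N}}=1$.

\emph{The critical set.} Suppose $2\tau_0\le t\le T$ and $|f(z,t)|$ is below a suitable power of $\Delta^{-1}$. We move $z$ onto $\Omega_E$, which increases $|f|$ by a factor $\Delta^{O(1)}$ at most. Consider the section of $\Omega_E$ orthogonal to $X(z)$ and its Poincar\'e map $\Pi$ for times near $t$. This map is defined on a ball of radius $\Delta^{-O(1)}$ and has $C^2$ norm $\Delta^{O(1)}$. By the definition of $\delta$,
\[
|(D\Pi(z)-1)^{-1}|\le C/\delta(T+1).
\]
Newton's method gives a fixed point within $\Delta^{O(1)}|f|$ of $z$, unique in a ball of radius $\Delta^{-O(1)}$.

Hence the relevant zeros of $f$ form a union $\mathcal P$ of circles $\gamma\times\{T_\gamma\}$, with disjoint embedded tubular neighbourhoods of radius $\Delta^{-O(1)}$. By a volume comparison their total length is at most $\Delta^{O(1)}$. Moreover, on the support of the integrand,
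\begin{equation}\label{loj}
|f|\ge\Delta^{-O(1)}\min\big(1,\operatorname{dist}(\cdot,\mathcal P)\big).
\end{equation}
On $\mathcal P$ we have $Df(\xi,\tau)=((F_t-1)\xi+\tau X,\nabla H\cdot\xi)$. The definition of $\delta$ therefore also gives
\begin{equation}\label{normal}
|Df\,y|\ge\Delta^{-O(1)}|y|
\end{equation}
for all real, and hence all complex, vectors $y$ normal to $\mathcal P$.

\emph{Away from the critical set.} Assume for now that $\Delta\le\hbar^{-\eta_N}$, with $\eta_N>0$ small. By (\ref{dPsi}) and $\operatorname{Im}\Psi\ge|w|^2/\Delta$,
\[
|\nabla\Psi|^2+\operatorname{Im}\Psi\ge\Delta^{-O(1)}|f|^2 .
\]
Cut off smoothly at distance $\hbar^{2/5}$ from $\mathcal P$. We apply non-stationary phase \cite[Thm.~7.7.1]{Hor} to the outer part, with phase $\Psi/\Delta^{O(1)}$. By (\ref{loj}) each step gains a factor $\hbar^{1/5}$, at the cost of a power of $\Delta$. After a number of steps depending only on $N$, this part is $O(\hbar^N\Delta^{O(1)})$.

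\emph{Near the critical set.} Use the time $s$ along a circle and the normal vector $y\in\R^6$ as coordinates. Let $\Psi''$ be the Hessian in $y$ at $y=0$. For complex $y$,
\[
|y|\,|\Psi''y|\ge\bar y^T(\operatorname{Im}\Psi'')y\ge\Delta^{-1}|Dw\,y|^2 .
\]
The $t$-direction is normal to $\mathcal P$. By (\ref{dPsi}), the $t$-component of $\Psi''y$ is $-DH\,y+O(\Delta^{O(1)}|Dw\,y|)$. Together with (\ref{normal}) these two facts give $|(\Psi'')^{-1}|\le\Delta^{O(1)}$.

Write $\Psi=S_\gamma+\frac12y^T\Psi''y+\Psi_3$. On the support of the cut-off, $\Psi_3/\hbar=O(\Delta^{O(1)}\hbar^{1/5})$, and the Gaussian factor has modulus at most one. We may thus replace $\ue^{\ui\Psi_3/\hbar}$, the amplitude and the Jacobian by Taylor polynomials of an order depending only on $N$. The resulting integrals of polynomials are given by Gaussian moments \cite[Lemma~7.7.3]{Hor}. The error in that lemma depends on $\Psi''$ only through $|(\Psi'')^{-1}|$, and with our cut-off each order again gains $\hbar^{1/5}$. All errors are $O(\hbar^N\Delta^{O(1)})$ per unit length of $\mathcal P$.

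The substitution $y=\sqrt\hbar\,y'$ cancels the prefactor $\hbar^{-3}$. The coefficient of $\hbar^{n/2}$ in the integrand has parity $(-1)^n$ in $y'$, so only integer powers of $\hbar$ survive. Integration over $s$ defines the $\mathcal A_{\gamma,k}$. The bound on the length of $\mathcal P$ gives the asserted estimates for their sum and for $R_N$.

By (\ref{Q0}), $\mathcal A_{\gamma,0}$ is the integral of $\tr(b_0(z_s)d(z_s,T_\gamma))$ against a density that depends only on $\tilde\rho(T_\gamma)$ and on the linearised flow along $\gamma$. This is the density of the scalar problem. It is evaluated in \cite{CRR} as
\[
\frac{\tilde\rho(T_\gamma)}{2\pi}\,\ue^{-\ui\pi\mu_\gamma/2}\,|\det(M_\gamma-1)|^{-1/2}\,\ud s,
\]
which proves (\ref{amp}).

The bounds on the coefficients do not involve $\hbar$. If $\Delta>\hbar^{-\eta_N}$, they and the trivial bound $O(T\hbar^{-3})$ for the left-hand side of (\ref{TF}) give $|R_N|\le\hbar^{-3}\Delta^{O(1)}\le\hbar^N\Delta^{O(1)}$. So the estimate holds for all $\hbar$.

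\emph{Finite regularity.} The partial sums of (\ref{random}) are smooth and converge in $C^{k_N}$, and the constants above are uniform for them. Fix $\hbar$, $T$ and $\rho$. The numbers $\delta(T+1)$ converge. So do the finitely many non-degenerate orbits and their coefficients, after enlarging $k_N$ if necessary. The left-hand side of (\ref{TF}) converges because the perturbations converge in operator norm and $\chi$ is supported in the gap. The estimate therefore passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{classical} and the Borel--Cantelli lemma, almost surely $\delta(T)\ge\ue^{-\Lambda T}$ for all large integers $T$. As $\delta$ is non-increasing, $\delta(T)\ge c_\omega\ue^{-\Lambda T}$ for all $T\geq1$. In particular all periodic orbits are non-degenerate.

Decompose $\tilde\rho$ by a partition of unity formed by the integer translates of one function. The piece near $t=n$ has $C^{k_N}$ norm $O(\ue^{-\Gamma|n|}\|\rho\|_\Gamma)$. Apply Proposition \ref{quantum} to it with $T=|n|+1$. The resulting bounds are summable if $\Gamma=\Gamma_0(1+\Lambda)+1$.
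\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
Let $T'(\hbar)=\lceil T(\hbar)\rceil+1$. Choose an increasing sequence of integers $T_\kappa\ge T_0(\kappa)$, $\kappa\ge12$, so large that
\[
T'(\hbar)\ge T_\kappa\quad\Longrightarrow\quad\Lambda(\kappa)T'(\hbar)\le\kappa^{-1}\log(1/\hbar).
\]
Let $\kappa_j$ be the least $\kappa$ with $j\le\Lambda(\kappa)T_{\kappa+1}$, and put $a_j=\ell_j^{\kappa_j}$. Since $\kappa_j\to\infty$, the potential is smooth. For $T_\kappa\le T<T_{\kappa+1}$, Proposition \ref{classical} applies with this $\kappa$. By Borel--Cantelli, almost surely $\delta(T'(\hbar))\geq\hbar^{o(1)}$. Proposition \ref{quantum} now gives the assertion.
\end{proof}

\section{Applications}

In this section $\varphi$ is a typical potential as in Theorem \ref{main}.

The first application concerns smoothings that involve every periodic orbit. A Gaussian $\rho$ of any width has $\|\rho\|_\Gamma<\infty$. The thermal smoothing at temperature $\hbar\Theta$ corresponds to $\tilde\rho(t)=\pi\Theta t/\sinh(\pi\Theta t)$, and is admissible for $\Theta>\Gamma/\pi$. In both cases the infinite series in (\ref{TF}) converges absolutely and is correct up to $O(\hbar^N)$. For $B=1$ the integral in (\ref{amp}) equals $T_\gamma^\#\tr d(z,T_\gamma)$, the spin weight of \cite{BK}.

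The second application is to averages of expectation values. In \cite{Bol} these are taken over intervals whose length is a fixed multiple of $\hbar$. Let now $I=[E-\hbar\lambda,E+\hbar\lambda]$, where $\lambda=\lambda(\hbar)\le1$ and $\lambda\log(1/\hbar)\to\infty$. Then
\[
\sum_{E_n\in I}\langle\psi_n,\hat B\psi_n\rangle
=\frac{2\lambda}{(2\pi)^3\hbar^2}\Big(\sum_\pm\int_{\Omega_E^\pm}\tr B^\pm\,\ud\Omega+o(1)\Big).
\]
To see this, reduce by linearity to $\hat B\ge0$, and take $\chi\geq0$ equal to one near $E$. Enclose the indicator function of $[-1,1]$ between Schwartz functions $\rho_\pm$ whose Fourier transforms have compact support and whose integrals are arbitrarily close to $2$. The functions $\rho_\pm(\cdot/\lambda)$ have $\|\cdot\|_\Gamma=\hbar^{-o(1)}$. By Theorem \ref{main} the orbit sum and the remainder are then at most $\hbar^{-o(1)}$, and $\mathcal W_0$ dominates.

Some exceptional potentials have to be excluded in Theorem \ref{main}: for a spherically symmetric field the orbits come in families, and (\ref{amp}) is not defined. The exceptional set depends on $E$. The constant $\Gamma$ that we obtain is very large, and the method gives no information on times that grow like a power of $1/\hbar$, which are the ones relevant to spectral statistics.

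\end{document}
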